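\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Av}{\mathcal{A}}
\newcommand{\bpsi}{\overline{\psi}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\title{On the non-vanishing of central values of\\
$\GL(n)\times\GL(2)$ $L$-functions for $n\le 7$}
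\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\pi$ be a unitary cuspidal automorphic representation of $\GL(n)$ over a
number field, with $4\le n\le 7$. We prove that $L(1/2,\pi\times\sigma)\ne0$
for infinitely many cuspidal representations $\sigma$ of $\PGL(2)$. Blomer, Li
and Miller proved this for self-dual $\pi$ of level one on $\GL(4)$ over $\Q$.
\end{abstract}

\section*{Introduction}

Let $F$ be a number field with adele ring $\A$, and let $\pi$ be a unitary
cuspidal automorphic representation of $\GL_n(\A)$. Our $L$-functions include
all local factors, except those indicated by a superscript.

In \cite[\S1.3]{BLM}, Blomer, Li and Miller ask, for $F=\Q$ and $m<n$, whether
there is always a self-dual cuspidal representation $\sigma$ of $\GL_m(\A)$
with
\begin{equation}
L(1/2,\pi\times\sigma)\ne0. \label{eq:nv}
\end{equation}
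For $m=2$ the case $n=3$ goes back to Li \cite{Li}. The case $n=4$ is solved in
\cite{BLM} when $\pi$ is self-dual and unramified at every prime. For twists by
arbitrary Dirichlet characters, non-vanishing is due to Luo \cite{Luo} for
$n=3$ and to Radziwi\l\l\ and Yang \cite{RY} for $n=4$. Certain cohomological
representations of higher rank can be treated $p$-adically \cite{DJR}. For a
general $\pi$ with $n\ge5$, we know of no earlier result for twists by either
$\GL_1$ or $\GL_2$.

Here we answer the question for $m=2$ and $n=4,5,6,7$, over every number field
and with no hypothesis on $\pi$. We also obtain simultaneous non-vanishing for
any collection of cuspidal representations of total degree at most seven.

If one averages the values \eqref{eq:nv} with the Petersson or Kuznetsov
formula, the difficulty is to find enough cancellation among the Kloosterman
sums for the diagonal term to survive. Our substitute for this average is a
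subregular Fourier coefficient $Z(u,w)$ of an Eisenstein series on a group of
type $D_5$, $E_6$, $E_7$ or $E_8$. One may think of it as a first moment of
$L(1/2+u,\pi\times\sigma)$, summed over all levels $N$ with weight $N^{-w}$,
although the proof does not use this description. The diagonal term appears as
a pole at $w=1$, and the continuation of the Eisenstein series provides the
cancellation. If the central values all vanished, then $Z(0,w)$ would vanish
identically, and we show that this is incompatible with the residue.

The idea of deducing non-vanishing from a pole of a Fourier coefficient of an
Eisenstein series is due to Bump, Friedberg and Hoffstein \cite{BFH}, who
applied it to quadratic twists. The $L$-values enter our argument through
Soudry's integral for $\SO_3\times\GL_n$ \cite{So}. Our computation of the
residue adapts an averaging device of Rodier \cite{Ro}, and the use of a twist
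to remove poles in Theorem~\ref{th:sim} follows Kim and Shahidi \cite{KS}.

\section*{Theorem statements}

We call a representation of $\PGL_2(F_v)$ \emph{spherical} if it has a non-zero
vector fixed by the standard maximal compact subgroup. Recall that cuspidal
representations of $\PGL_2(\A)$ are self-dual.

\begin{thm}\label{th:main}
Let $\pi$ be a unitary cuspidal representation of $\GL_n(\A)$, where
$4\le n\le7$. Let $v_0$ be a finite place at which $\pi$ is unramified, let
$\sigma_0$ be an irreducible supercuspidal representation of $\PGL_2(F_{v_0})$,
and let $\Sigma$ be a finite set of places not containing $v_0$. Then there is
a cuspidal representation $\sigma$ of $\PGL_2(\A)$ such that
\begin{itemize}
\item $\sigma_{v_0}\cong\sigma_0$;
\item $\sigma_v$ is spherical for every $v\in\Sigma$;
\item $L(1/2,\pi\times\sigma)\ne0$.
\end{itemize}
In particular, \eqref{eq:nv} holds for infinitely many cuspidal
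representations $\sigma$ of $\PGL_2(\A)$.
\end{thm}

We deduce this at the end of the paper from
Propositions~\ref{pr:van}, \ref{pr:res} and~\ref{pr:poles}.

\begin{cor}
Let $g$ be a holomorphic newform of weight at least $2$ without complex
multiplication, and let $3\le k\le6$. Then
$L(1/2,\mathrm{Sym}^kg\times f)\ne0$ for infinitely many even Maass newforms
$f$ with trivial character.
\end{cor}

\begin{proof}
The symmetric powers are automorphic and cuspidal \cite{NT}. Take $F=\Q$ and
$\Sigma=\{\infty\}$, and vary $\sigma_0$.
\end{proof}

If the twisting form may have a central character, we can treat several
$L$-functions at once.

\begin{thm}\label{th:sim}
Let $\pi_1,\dots,\pi_r$ be unitary cuspidal representations of
$\GL_{n_1}(\A),\dots,\GL_{n_r}(\A)$, where $n_1+\dots+n_r\le7$. For every Hecke
character $\chi$ of sufficiently large prime order, there are infinitely many
cuspidal representations $\sigma$ of $\PGL_2(\A)$ with
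\[
\prod_{i=1}^r L\bigl(1/2,\pi_i\times(\sigma\otimes\chi)\bigr)\ne0 .
\]
\end{thm}

Several questions remain. We obtain no bound for the conductor of $\sigma$, and
we do not prescribe discrete series at the real places. For $n=8$ the Dynkin
diagram in our construction becomes the affine diagram of $E_8$, so the method
as it stands ends at $n=7$.

\section*{Proof of the main result}

We start by describing the group and the Fourier coefficient. Let $T$ be a
split maximal torus of the Chevalley group $E_8$. Number the simple roots
$\alpha_i$ so that $1,3,4,5,6,7,8$ is a chain and $2$ is joined to $4$. We
identify roots with coroots, and write $s_i$ for the simple reflections,
$\xi_i$ for the fundamental coweights, and $U_\alpha=\{x_\alpha(t)\}$ for the
root groups. Let $G\supset T$ be the Levi subgroup with simple roots
$\alpha_1,\dots,\alpha_{n+1}$, and let $N$ be its standard maximal unipotent
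subgroup. For a cocharacter $\lambda$ of $T$, let $P(\lambda)\subset G$ be the
parabolic subgroup whose roots satisfy $\langle\alpha,\lambda\rangle\ge0$.

Let $N'$ be the product of the root groups of $N$ other than $U_{\alpha_2}$ and
$U_{\alpha_3}$, and put
\[
N_H=\{x_{\alpha_2}(t)x_{\alpha_3}(t)\},\qquad V=N'N_H .
\]
Let $e:N'\to\mathbb{G}_a$ be the homomorphism obtained by adding, with signs,
the coordinates belonging to
\[
\alpha_1,\quad \alpha_2+\alpha_4,\quad\alpha_3+\alpha_4,\quad
\alpha_5,\ \dots,\ \alpha_{n+1}.
\]
Choose the signs so that $e$ vanishes on commutators of $N_H$ with
$U_{\alpha_4}$. Then $N_H$ fixes $e$, and we extend $e$ to $V$ by
$e(x_{\alpha_2}(t)x_{\alpha_3}(t))=t$. Fix a non-trivial character $\psi$ of
$F\backslash\A$, and write $\psi(x)$ for $\psi(e(x))$ when $x\in V(\A)$. As
usual, $[V]$ means $V(F)\backslash V(\A)$.

Let $V_0\subset V$ be the subgroup on which the $\alpha_4$-coordinate is zero.
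It is normal in $N$. Moreover $N=VU_{\alpha_3}$ fixes $e|_{V_0}$, because
commutators of $U_{\alpha_3}$ with $V_0$ involve only $\alpha_1+\alpha_3$ and
roots of height at least three. Put $r_i=\langle\alpha_i,\lambda\rangle$ and
\[
\kappa(\lambda)=\max\{r_1,\ r_2+r_4,\ r_3+r_4,\ r_5,\dots,r_{n+1},\
\min(r_2,r_3)\}.
\]
Each entry corresponds to a one-parameter subgroup of $V_0$ on which $e$ is an
isomorphism. Hence the following holds over any field $k$, for any
$N(k)$-conjugate $P'$ of $P(\lambda)$:
\begin{equation}\label{eq:crit}
\kappa(\lambda)\ge0\ \Longrightarrow\ e(V\cap P')=k,\qquad
\kappa(\lambda)>0\ \Longrightarrow\ e(V\cap R_u(P'))=k .
\end{equation}
Here $R_u$ denotes the unipotent radical. By the Bruhat decomposition, every
parabolic subgroup over $k$ is such a $P'$.

\begin{lem}\label{le:orb}
Let $\lambda_-$ be the antidominant conjugate of $\lambda$ under the Weyl group
of $G$.
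\begin{itemize}
\item[(a)] If $\kappa(\lambda)\le0$ and $\lambda_-=-\xi_3$, then $\lambda$ is
$-\xi_3$ or $-s_3\xi_3$.
\item[(b)] If $\kappa(\lambda)<0$, then $\lambda_-$ is orthogonal to at most
one simple root of $G$. If it is orthogonal to $\alpha_1$, then
$\lambda=s_3\lambda_-$.
\end{itemize}
\end{lem}

\begin{proof}
If $\kappa(\lambda)\le0$, then at most one $r_i$ is positive, and it is one of
$r_2,r_3,r_4$. We pass to $\lambda_-$ by repeatedly reflecting in a positive
coordinate. The reflection $s_j$ changes the sign of $r_j$ and adds $r_j$ to
its neighbours. By the inequalities $\kappa(\lambda)\le0$, the reflections used
form an initial segment of one of the sequences
\[
(s_2),\qquad (s_3,s_1),\qquad (s_4,s_5,\dots,s_{n+1}).
\]
After each step the coordinate just reflected is negative, and only the next
one in the sequence can be positive. In (a), the last reflection, if there is
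one, must therefore be $s_3$.

If $\kappa(\lambda)<0$, then at most one $r_i$ is non-negative at the start,
and it is not $r_1$. After each step only the next coordinate in the sequence
can be non-negative. This gives (b).
\end{proof}

\medskip

To define the Eisenstein series we use a second base, $\beta_i=-s_3\alpha_i$.
Write a cocharacter of $T$ as $(c;m)$, where $c$ is its $\beta_1$-coefficient
and $m\in\Z^7=\bigoplus\Z\epsilon_i$ is its image under
\[
\beta_1\mapsto0,\quad \beta_2\mapsto\epsilon_2-\epsilon_1,\quad
\beta_3\mapsto\epsilon_1+\epsilon_2,\quad
\beta_i\mapsto\epsilon_{i-1}-\epsilon_{i-2}\quad(4\le i\le 8).
\]
Put $|m|=\sum m_i$ and $\epsilon_I=\sum_{i\in I}\epsilon_i$. The roots of $G$
which are positive for this base are
\begin{equation}\label{eq:roots}
(0;\epsilon_j\pm\epsilon_i),\ i<j;\qquad (1;\epsilon_I),\ \#I\text{ even};
\qquad(2;\epsilon_I),\ \#I=6;\qquad (2;\epsilon_I+\epsilon_i),\ \#I=7,
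\end{equation}
with all indices at most $n$. We have
$\langle(c;m),\beta_1\rangle=2c-|m|/2$.

Let $P$, $Q$ and $R$ be the parabolic subgroups of $G$, standard for this base,
obtained by omitting $\beta_1$, by omitting $\beta_3$, and by omitting both.
Thus $P=P(-\xi_1)$ and $Q=P(-s_3\xi_3)$. The Levi subgroup $M$ of $P$ has
derived group $\Spin_{2n}$, and $c$ defines a character of $M$. The unipotent
radical $N_1$ of the parabolic opposite to $P$ lies in $V$. The Levi subgroup
$J$ of $R$ has roots $(0;\epsilon_i-\epsilon_j)$, and the first $n$ coordinates
of $m$ define a homomorphism $\iota:J\to\GL_n$. The Levi subgroup of $Q$ is
$J\cdot\SL_2$, where the $\SL_2$ belongs to $\beta_1=-\alpha_1-\alpha_3$.

We treat both theorems together. Let $\Pi$ be an isobaric sum of distinct
unitary cuspidal representations, of total degree $n$. We realize it by cusp
forms or by Eisenstein series. Since the summands are distinct, its global
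Whittaker functional is non-zero. Consider the normalized induction
\[
I(u,w)=\mathrm{Ind}_{R(\A)}^{G(\A)}
\bigl((\Pi\circ\iota)\,|\det\iota|^u\,|c|^w\bigr).
\]
For a holomorphic section $f$ of $I(u,w)$, let $E(f)$ be the Eisenstein series,
and set
\[
Z_f(u,w)=\int_{[V]}E(f)(x)\,\bpsi(x)\,dx .
\]
This is meromorphic on $\C^2$. Our sections will be smooth, but not finite
under the maximal compact subgroup at infinity. By Lapid's theorem \cite{La},
Eisenstein series extend to a meromorphic family of continuous operators on
smooth sections. So functional equations, and restrictions on singularities
that hold for all $K_\infty$-finite vectors, pass to smooth vectors by density.

\medskip

Next we relate $Z_f$ to the $L$-values. The group $R\cap M$ determines a Siegel
parabolic $R_M$ of $\SO_{2n}$, whose Levi subgroup $\GL_n$ is compatible with
$\iota$. Let $\tau_u$ be the representation of $\SO_{2n}(\A)$ induced from
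$\Pi|\det|^u$, and write $E_M(\varphi)$ for its Eisenstein series, which is
holomorphic at $u=0$. The groups $M$, $\Spin_{2n}$ and $\SO_{2n}$ have the same
flag varieties and unipotent subgroups. Restriction to $\Spin_{2n}$ therefore
identifies sections on $M$ with sections of $\tau_u$, and the corresponding
Eisenstein series agree on unipotent elements.

The group $U=N'\cap M$ is the unipotent radical of a parabolic subgroup of
$\SO_{2n}$ with Levi subgroup $\GL_1^{n-2}\times\SO_4$. The stabilizer of
$e|_U$ in $\SO_4$ is $H=\SO_3\cong\PGL_2$. It has a Borel subgroup
$B_H\subset R_M$ generated by $N_H$ and the elements
$h(y)=\diag(y,1,\dots,1)$ of $\GL_n$. Let $\overline N_H$ be the opposite
unipotent subgroup of $H$.

Let $Y$ be the product of the root groups of $N$ not contained in $R$. Then
$Y=Y_MN_1$, where $Y_M\subset U$ has the roots $(0;-\epsilon_i-\epsilon_j)$
with $\{i,j\}\neq\{1,2\}$. The open set $\Omega=R_MUH$ fibres over
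$B_H\backslash H$, with fibres $R_MY_Mh$. It is the union of the two Bruhat
cells belonging to $-\xi_3$ and $-s_3\xi_3$. Lemma~\ref{le:orb}(a) holds in $M$
with $r_1$ omitted, and for a Siegel parabolic one of $r_2,r_3$ is zero. Thus
\begin{equation}\label{eq:outside}
\text{$e$ is non-trivial on $U\cap R_u(g^{-1}R_Mg)$ whenever $g\notin\Omega$.}
\end{equation}

The group $V\cap R_M$ maps isomorphically onto the upper triangular unipotent
subgroup of $\GL_n$, on which $\psi$ becomes a non-degenerate character. Let
$\WW=\prod\WW_v$ be the corresponding Whittaker functional on $\Pi$. For a
local section $\varphi$ of $\tau_u$ and $\Rea u$ large, put
\[
\ell_v(\varphi)=\int_{Y_M(F_v)}\WW_v(\varphi(x))\,\bpsi(x)\,dx .
\]
This functional transforms by $\psi$ under $UN_H$. A change of variable, with
Jacobian $|y|^{2-n}$, gives
\begin{equation}\label{eq:torus}
\ell_v(h(y)\varphi)=|y|^{u-(n-3)/2}
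\int_{Y_M(F_v)}\WW_v\bigl(\Pi_v(h(y))\varphi(x)\bigr)\,\bpsi(x)\,dx .
\end{equation}

We shall use two local constructions. First, let $\phi\in\Pi_v$,
$\Phi_1\in C_c^\infty(Y_M(F_v))$ and
$\Phi_2\in C_c^\infty(\overline N_H(F_v))$, with
$\int\Phi_1\bpsi=\Phi_2(1)=1$. There is an entire section of $\tau_u$,
supported in the open set $R_MY_M\overline N_H$, with
\begin{equation}\label{eq:special}
\varphi(xx')=\Phi_1(x)\Phi_2(x')\phi\qquad(x\in Y_M,\ x'\in\overline N_H).
\end{equation}
Second, fix $\Phi\in C_c^\infty(N_1(F_v))$ with $\int\Phi\bpsi=1$. Any local
section $\varphi$ of $\tau_u$ gives a section $f_\varphi$ of $I(u,w)$,
supported in $PN_1$, with $f_\varphi(gx)=\Phi(x)\varphi(g)$ for $g\in M$ and
$x\in N_1$. It satisfies
\begin{equation}\label{eq:lift}
\int_{Y(F_v)}\WW_v(f_\varphi(x))\,\bpsi(x)\,dx=\ell_v(\varphi).
\end{equation}

Let $S$ be a finite set of places containing $\Sigma$, $v_0$, the places above
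$2$ and $\infty$, and the places where $\Pi$ or $\psi$ is ramified. Outside $S$
we normalize $\WW_v$ to be $1$ on the spherical vector. Let $\FF$ be the set of
cuspidal representations of $H(\A)$ which have component $\sigma_0$ at $v_0$
and are spherical at the other places of $S$.

For $v\in S$ we define a compactly supported measure $\mu_v$ on $H(F_v)$. At
$v_0$ its density is a matrix coefficient of $\sigma_0$ whose integral against
$\psi$ over $N_H(F_{v_0})$ is non-zero. This exists because $\sigma_0$ is
generic. Elsewhere $\mu_v$ is the Haar measure of a conjugate of the standard
maximal compact subgroup. At finite places we choose the conjugate so that
$\psi$ is trivial on its intersection with $N_H$.

Integrating a vector $\phi$ against a Schwartz function on $U_{\alpha_2}(F_v)$
multiplies $\WW_v(\Pi_v(h(y))\phi)$ by the Fourier transform of that function.
So we may choose $\phi$ such that this function of $y$ is a non-negative bump
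function at $y=1$. Take $\Phi_2$ to be a non-negative bump function as well,
let $\varphi$ be as in \eqref{eq:special}, and put
$\varphi_v=\tau_u(\mu_v)\varphi$. By \eqref{eq:torus}, at $u=0$ the function
$h\mapsto\ell_v(h\varphi)$ is $\psi$ on $N_H$ times a non-negative bump
function in the transverse directions. If the supports are small enough, it
follows that
\begin{itemize}
\item $\ell_v(\varphi_v)\ne0$ at $u=0$;
\item $h\mapsto\ell_v(h\varphi_v)$ is smooth, entire in $u$, and supported in a
fixed compact subset of $N_H(F_v)\backslash H(F_v)$.
\end{itemize}
Call a section $f=\bigotimes f_v$ \emph{adapted} if $f_v=f_{\varphi_v}$ for
$v\in S$, while the other $f_v$ are polynomial in $q_v^{\pm u},q_v^{\pm w}$ and
almost all of them are the normalized spherical section. Here $q=q_v$ is the
size of the residue field. For $v\notin S$ we write $\OO$ for the ring of
integers, $\varpi$ for a uniformizer, and $a=\diag(a_1,\dots,a_n)$ for the
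Satake parameter of $\Pi_v$.

\begin{lem}\label{le:rec}
Let $v\notin S$, and let $\varphi$ be a local section which is polynomial in
$q^{\pm u}$. Then $\ell_v(h(y)\varphi)$ is polynomial in $q^{\pm u}$, vanishes
for large $|y|$, and depends only on $|y|$ for small $|y|$. For $j$ beyond a
bound independent of $u$, the sequence $\ell_v(h(\varpi^j)\varphi)$ satisfies
the linear recurrence with characteristic polynomial
$\prod_i(X-a_iq^{-u-1})$.
\end{lem}

\begin{proof}
A unipotent radical acts trivially on the fibre of an induced representation.
By \eqref{eq:outside} and \cite[6.9]{BZ}, the $\C[q^{\pm u}]$-valued sections
over the complement of $\Omega$ therefore have no $(U,\psi)$-coinvariants. By
\cite[2.33]{BZ}, the average of $\varphi$ against $\bpsi$ over a large compact
open subgroup of $U(F_v)$ is supported in $\Omega$. Averaging does not change
$\ell_v(h\varphi)$ for $h\in H(F_v)$, and it makes the integrand in
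\eqref{eq:torus} compactly supported.

So $\ell_v(h(y)\varphi)$ is a finite $\C[q^{\pm u}]$-linear combination of
functions $|y|^{u-(n-3)/2}W(h(y))$, with $W$ in the Whittaker model of $\Pi_v$.
These vanish for large $|y|$. The other assertions follow because, for every
character $\eta$ of $F_v^\times$, the integral
$\int W(h(y))\eta(y)|y|^{s-(n-1)/2}d^\times y$ lies in
$L(s,\Pi_v\otimes\eta)\,\C[q^{\pm s}]$ \cite{JPSS}.
\end{proof}

\begin{prop}\label{pr:van}
Suppose $L^S(s,\Pi\times\sigma)$ vanishes to order at least $d$ at $s=1/2$ for
every $\sigma\in\FF$. Then $Z_f$ vanishes to order at least $d$ along the line
$u=0$, for every adapted $f$.
\end{prop}

\begin{proof}
Let $\varphi$ be a factorizable section of $\tau_u$, equal to $\varphi_v$ for
$v\in S$ and polynomial in $q_v^{\pm u}$ elsewhere. Put
\[
b(h;\varphi)=\int_{[U]}E_M(\varphi)(xh)\,\bpsi(x)\,dx\qquad(h\in H(\A)).
\]
This function on $[H]$ has uniform moderate growth, and it is cuspidal because
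of $\mu_{v_0}$. So it and its derivatives in $u$ are rapidly decreasing. By the
choice of the $\mu_v$, they are orthogonal to all cuspidal representations
outside $\FF$.

Let $\theta$ be a factorizable cusp form in some $\sigma\in\FF$, with
$\bpsi$-Whittaker function $\prod W_{\theta,v}$. Unfold $E_M$ for $\Rea u$
large. By \eqref{eq:outside} only $\Omega$ contributes. This is a single orbit
of $UH$, with stabilizer $(U\cap R_M)B_H$. Inserting the Fourier expansion of
$\theta$, we obtain
\[
\int_{[H]}b(h;\varphi)\theta(h)\,dh=\prod_v\Psi_v(u),\qquad
\Psi_v(u)=\int_{N_H(F_v)\backslash H(F_v)}
\ell_v(h\varphi_v)W_{\theta,v}(h)\,dh .
\]
The $\Psi_v$ are Soudry's local integrals for $\SO_3\times\GL_n$. By
\cite[\S12]{So}, for $v$ outside a finite set $S'\supset S$ we have
\[
\Psi_v(u)=\frac{L(u+1/2,\Pi_v\times\sigma_v)}{L(2u+1,\Pi_v,\wedge^2)} .
\]
For $v\in S$, the integral $\Psi_v$ is entire by construction.

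Let $v\in S'\smallsetminus S$, and write
$L(s,\sigma_v)=\prod_k(1-b_kq^{-s})^{-1}$. By the Iwasawa decomposition,
$\Psi_v$ is a finite sum of series $\sum_j q^jA_jB_j$. For large $j$, the
sequence $A_j$ satisfies the recurrence of Lemma~\ref{le:rec}, and $B_j$
satisfies the recurrence with roots $b_kq^{-1/2}$. Hence $q^jA_jB_j$ satisfies
the recurrence with roots $a_ib_kq^{-u-1/2}$, and
$\Psi_v(u)/L(u+1/2,\Pi_v\times\sigma_v)$ is entire.

The global integral is thus an entire multiple of
$L^S(u+1/2,\Pi\times\sigma)/L^{S'}(2u+1,\Pi,\wedge^2)$. Partial exterior square
and Rankin--Selberg $L$-functions of unitary cuspidal representations have no
zero at $1$ \cite[Th.~5.1]{Sh}. So the integral vanishes to order at least $d$
at $u=0$. Since this holds for every $\theta$, the same is true of
$b(\,\cdot\,;\varphi)$.

Now take $u$ near $0$ and $\Rea w$ large. Then $E(f)$ is the sum over
$P(F)\backslash G(F)$ of translates of $E_M$, with absolute and locally uniform
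convergence. The set $PN_1$ is stable under right multiplication by $V$ and
contains the support of $f_{v_0}$. So only the cosets represented by $N_1(F)$
contribute to $Z_f$, and
\[
Z_f(u,w)=\int_{N_1(\A)}\bpsi(x)\int_{[N_H]}b(h;\varphi^x)\,\bpsi(h)\,dh\,dx,
\qquad \varphi^x(g)=f(gx).
\]
Each $\varphi^x$ is a scalar multiple of a section of the kind just considered.
This proves the claim for large $\Rea w$, and hence along the whole line.
\end{proof}

\medskip

Our next task is to compute the residue $\RR_f(u)$ of $Z_f$ at $w=1$. Let
$f=\bigotimes f_v$ be any factorizable section, equal to the normalized
spherical section outside a finite set $S'\supset S$, and take $\Rea u$ large.
Summing first over $R(F)\backslash Q(F)$ gives an Eisenstein series on $\SL_2$,
which has a simple pole with constant residue at $w=1$. So the residue of
$E(f)$ is a non-zero constant times the convergent Eisenstein series for $Q$
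formed from $f^\flat=\bigotimes f_v^\flat$. Here $f^\flat_v$ is the normalized
spherical section for $v\notin S'$, and
\[
f_v^\flat(g)=\int_{U_{\alpha_1+\alpha_3}(F_v)}f_v(xg)\,dx\qquad(v\in S',\ w=1).
\]
The function $f^\flat$ is left invariant under $\SL_2\cdot R_u(Q)$.

Split $Q(F)\backslash G(F)$ into $V(F)$-orbits. The orbit of $\gamma$
contributes nothing to the Fourier coefficient if $e$ is non-trivial on
$V\cap\gamma^{-1}\SL_2R_u(Q)\gamma$. By \eqref{eq:crit} and
Lemma~\ref{le:orb}(a), this leaves only the cells of $P(-\xi_3)$ and of $Q$.
The first is excluded too, since the $\SL_2$ factor of $P(-\xi_3)$ contains
$U_{\alpha_1}\subset V_0$.

We have $N\cap R_u(Q)=U_{\alpha_3}$. So the cell of $Q$ is a single $V$-orbit,
and $V\cap Q$ maps isomorphically onto a maximal unipotent subgroup of
$J\cdot\SL_2$. The character $\psi$ is trivial on $U_{\alpha_1+\alpha_3}$, so
integration over $[V\cap Q]$ produces $\WW$. Let $Y_Q$ be the product of the
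root groups of $N$ not in $Q$, so that $Y=U_{\alpha_1+\alpha_3}Y_Q$. We arrive
at
\begin{equation}\label{eq:res}
\RR_f(u)=C\prod_{v\in S'}\int_{Y(F_v)}\WW_v(f_v(x))\,\bpsi(x)\,dx\
\prod_{v\notin S'}D_v(u),
\end{equation}
where $C\neq0$ depends only on $S'$, and
$D_v(u)=\int_{Y_Q(F_v)}\WW_v(f_v^\flat(x))\,\bpsi(x)\,dx$.

We evaluate $D_v$ with the help of an averaging operator. Fix $v\notin S$. Let
$K=G(\OO)$, and let $K_1$ be its first congruence subgroup. Put
$\delta=\sum_{i\ne4}\xi_i$ and $t=\delta(\varpi)$. Then $t$ normalizes $V$, and
$e(txt^{-1})=\varpi e(x)$. For a vector $g$ in a smooth representation of
$G(F_v)$, let $\Av g$ be the mean of $\bpsi(x)\,xg$ over $x\in t^{-1}V(\OO)t$.
Any functional which transforms by $\psi$ under $V(F_v)$ takes the same value
on $g$ and on $\Av g$.

\begin{lem}\label{le:av}
Suppose $g$ is fixed by $K$. Then $t\Av g$ is fixed by $K_1$, and $V(\OO)$ acts
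on it by the character $\psi(\varpi^{-1}e(x))$. If the representation is a
subquotient of one induced from an unramified character of a parabolic subgroup
of semisimple rank two, then $\Av g=0$.
\end{lem}

\begin{proof}
The vector $t\Av g$ is the projection of $tg$ onto the stated character of
$V(\OO)$. This character extends to $V(\OO)K_1$, trivially on $K_1$. The group
$tKt^{-1}$ fixes $tg$. It contains $T(\OO)$, $U_{\alpha_3}(\varpi\OO)$ and
$U_{-\alpha}(\OO)$ for all roots $\alpha$ of $N$, so
$K_1=V(\varpi\OO)(K_1\cap tKt^{-1})$. Hence the projection may be taken over
$V(\OO)K_1$, which proves the first assertion.

In the induced representation, a vector with these transformation properties is
a function on a flag variety over the residue field. It vanishes at any point
on whose stabilizer in $V$ the map $e$ is surjective. In semisimple rank two
every point is of this kind, by \eqref{eq:crit} and Lemma~\ref{le:orb}(b).
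Taking isotypic vectors for a compact group is exact, so there are no such
vectors in any subquotient.
\end{proof}

\begin{lem}\label{le:unr}
For $\Rea u$ large,
\[
D_v(u)=\det\Bigl(1-\frac{\wedge^2a}{q^{2+2u}}\Bigr)
\det\Bigl(1-\frac{\wedge^4a}{q^{2+4u}}\Bigr)
\det\Bigl(1-\frac{\wedge^6a}{q^{3+6u}}\Bigr)
\det\Bigl(1-\frac{a\otimes\wedge^7a}{q^{3+8u}}\Bigr),
\]
where a factor involving $\wedge^k$ with $k>n$ is omitted.
\end{lem}

\begin{proof}
Regard $a$ as a variable, and put $z_i=a_iq^{-u-1/2}$. On the connected domain
where $\Rea u$ is large in terms of $a$, the integral $D_v$ is a symmetric
holomorphic function of $z_1,\dots,z_n$. It tends to $1$, the contribution of
$Y_Q(\OO)$, as $\Rea u\to\infty$.

For $\nu=(c;m)$ put $z^\nu=q^c\prod_{i\le n}z_i^{m_i}$. Let $g_z$ be the
normalized spherical function in the principal series induced from the
character $\nu(\varpi)\mapsto z^\nu$ and the Borel subgroup of the base
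$(\beta_i)$. Since $z^{\beta_1}=q$, it lies in the representation induced from
a character of the parabolic $P_0$ with Levi roots $\pm\beta_1$. We have
$P_0=P(s_3\lambda_-)$ with $\lambda_-=-\sum_{i\ne1}\xi_i$, and the cell
$X=P_0\backslash P_0N$ is identified with $U_{\alpha_1+\alpha_3}\backslash V$.
The Casselman--Shalika formula for $\GL_n$ \cite{CS} gives
\[
\Lambda(z):=\int_{X(F_v)}g_z(x)\,\bpsi(x)\,dx
=D_v(u)\prod_{i<j}(1-q^{-1}z_j/z_i)
\]
on a non-empty open set where the integral converges absolutely. By
\eqref{eq:roots}, the lemma asserts that $\Lambda(z)$ is equal to
\[
\Delta(z)=\prod_{\beta}(1-q^{-1}z^\beta),
\]
where $\beta$ runs over the roots \eqref{eq:roots} with
$\langle\beta,\beta_1\rangle\le0$.

We first show that $\Lambda$ is a Laurent polynomial. Replace $g_z$ by
$\Av g_z$ and conjugate the variable by $t$. This shows that $\Lambda(z)$ is a
constant multiple of
\[
z^{-\delta}\int_{X(F_v)}(t\Av g_z)(x)\,\bpsi(\varpi^{-1}e(x))\,dx .
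\]
By Lemma~\ref{le:av}, \eqref{eq:crit} and Lemma~\ref{le:orb}(b), the integrand
vanishes unless the reduction of $x$ in the flag variety lies in $X$. A point
of $X(F_v)$ with this property belongs to $X(\OO)$. So the integral is
$(t\Av g_z)(1)$, a weighted average of values of $g_z$ on $KtK$.

The Iwasawa projection of $KtK$ lies in the convex hull of the Weyl orbit of
$\delta$. Thus $\Lambda$ is a Laurent polynomial. Its \emph{width} in $z_n$,
meaning the largest exponent minus the smallest, is at most the coefficient of
$\alpha_{n+1}$ in $\delta-\delta_-$. Now $\delta-\delta_-$ is the sum of the
roots of $N$ minus twice the fundamental weight of $G$ at $\alpha_4$. For
$n=4,5,6,7$ the coefficient is therefore
\[
10-3=7,\qquad 16-4=12,\qquad 27-6=21,\qquad 58-12=46 .
\]
The width of $\Delta$ in $z_n$ is $2(n-1)+\binom{n-1}3+\binom{n-1}5$, plus $8$
when $n=7$. These are the same four numbers.

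Next we show that $\Delta$ divides $\Lambda$. The factors of $\Delta$ are
irreducible and pairwise coprime, so it suffices to prove that $\Av g_z=0$ at a
generic point of each hypersurface $z^\beta=q$. The roots $\beta_1,\beta$ form
a base of a Levi subsystem of type $A_1\times A_1$ or $A_2$. Choose a Borel
subgroup for which both are simple. The intertwining operator to its principal
series involves only roots $\gamma$ outside the span of $\beta_1$ and $\beta$.
At a generic point these satisfy $z^\gamma\ne1,q^{\pm1}$, so the operator is an
isomorphism. Since $z^{\beta_1}=z^\beta=q$, the image of $g_z$ lies in a
representation induced from a character of a parabolic of semisimple rank two.
Lemma~\ref{le:av} gives $\Av g_z=0$.

It follows that $\Lambda/\Delta$ is a symmetric Laurent polynomial of width
zero in $z_n$. It is thus a constant times a power of $z_1\cdots z_n$. Letting
$\Rea u\to\infty$ shows that it equals $1$.
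\end{proof}

We need the product of the $D_v$ on the half-plane $\Rea u\ge0$. By
\cite{LRS} we have $|a_i|^{\pm1}\le q^{1/2-1/50}$, and $|\det a|=1$. Hence no
$D_v$ vanishes there. The same bounds show that each determinant in
Lemma~\ref{le:unr} is $1+O(q^{-1-1/25})$, except the second one when $n=7$,
which is
\[
1-q^{-2-4u}\tr\wedge^4a+O(q^{-1-3/25}).
\]
In that case put $p_k=\tr a^k$. By unitarity and Newton's identities,
\[
|\tr\wedge^4a|=|\tr\wedge^3a|\le|p_1|^3+|p_1p_2|+|p_3|
\ll q^{1/2}|p_1|^2+q^{-1/2}|p_2|^2+|p_3| .
\]
Rankin--Selberg theory gives $\sum_v|p_1|^2q^{-3/2}<\infty$. Jiang
\cite[Th.~1.2]{Ji} has proved Hypothesis H for cuspidal representations over
every number field; applied to the summands of $\Pi$, it gives
$\sum_v|p_k|^2q^{-k}\log^2q<\infty$ for each $k\ge2$. We use Cauchy--Schwarz
and $\sum_v(q\log^2q)^{-1}<\infty$ for the term $p_3$, and conclude that
$\sum_vq^{-2}|\tr\wedge^4a|$ converges.

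So $\prod D_v(u)$ converges absolutely and uniformly on $\Rea u\ge0$, and it is
non-zero at $u=0$. With \eqref{eq:lift} and \eqref{eq:res}, this yields the
next proposition.

\begin{prop}\label{pr:res}
Suppose $f_v$ is the normalized spherical section for $v\notin S'$, and
$f_v=f_{\varphi_v}$ with $\ell_v(\varphi_v)$ entire for $v\in S'$. Then
\[
\lim_{u\to0^+}\RR_f(u)=C'\prod_{v\in S'}\ell_v(\varphi_v)\big|_{u=0},
\]
where $C'\ne0$ does not depend on the $\varphi_v$.
\end{prop}

\medskip

We must still find the other singularities of $Z_f$ through the point $(0,1)$.
We use the following facts from Langlands' theory; see \cite[Ch.~IV]{MW}, and
also \cite{Kim} for the last one.
\begin{itemize}
\item The singularities of a cuspidal Eisenstein series are those of the
intertwining operators in its constant terms, applied to the given section.
\item Each of these operators is a product of rank one operators. There is at
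most one factor for each reduced positive relative root $\beta$, and it is
conjugate to the operator of the corresponding Levi subgroup $M_\beta$.
\item A rank one operator with unitary cuspidal data is holomorphic on the
imaginary axis. Its poles on the positive real axis are simple, and their
residues are constant terms of square-integrable forms on $M_\beta$.
\item Such a pole can occur only if the relative Weyl group of $M_\beta$ has a
non-trivial element, and this element fixes the inducing representation.
\end{itemize}
The operator belonging to a root $(c;m)$ has argument $cw+|m|u$. So the roots
with $c=0$ cause no singularity at $(0,1)$.

\begin{prop}\label{pr:poles}
Suppose $\Pi=\pi$ is cuspidal, with central character $\omega$, and let $f$ be
adapted. If $n$ is odd or $\omega\ne1$, then $(w-1)Z_f$ is holomorphic at
$(0,1)$. In the remaining case, $(w-1)(w+nu-1)Z_f$ is holomorphic there.
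\end{prop}

\begin{proof}
We go through \eqref{eq:roots} according to the pair $(c,|m|)$. The pair
$(1,0)$ gives the pole along $w=1$. For even $n$, the pair $(1,n)$ gives an
$\SL_2$ operator for the character $\omega|\cdot|^{w+nu}$, which is singular at
$(0,1)$ only if $\omega=1$. For $n=6$, the pair $(2,6)$ gives an $\SL_2$
operator at the argument $2$, where it is regular.

For odd $n$, the pair $(1,2)$ gives a group $M_\beta$ of type $D_n$. The pair
$(1,n-1)$ gives a group of type $A_n$, as does $(2,6)$ when $n=7$. In these
groups the relative Weyl group of $A_{n-1}$ is trivial, so there is no pole.

There remain the pairs $(1,k)$ with $(n,k)=(4,2),(6,2),(6,4),(7,4)$. Here
$M_\beta$ has type $D_4,D_6,D_6,E_7$ respectively, the last containing also the
roots with $(c,|m|)=(2,8)$. Choose $v_1\notin S$ where $f$ is spherical, such
that $\omega_{v_1}=1$ if $\omega$ has finite order. Replacing $f_{v_1}$ by
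$\Av f_{v_1}$ does not change $Z_f$. We claim that it removes the poles of these
operators along the lines $w+ku=1$, whatever the other components of $f$ may
be.

Suppose there is such a pole. Up to the Weyl group of $J$, the non-trivial
relative Weyl element is $-1$ on the span of the roots of $M_\beta$ and the
identity on its orthogonal complement. It fixes $\pi\circ\iota$, and we read
off what this means for the Satake parameters.

For even $n$ it sends $(0;\epsilon_i+\epsilon_7)$, with $i\le n$, to a
cocharacter with $m=\epsilon_{\{1,\dots,n\}}-\epsilon_i+\epsilon_7$. So at each
$v\notin S$ the multiset $\{a_i\}$ is stable under
$y\mapsto\omega_v(\varpi)/y$. Taking products gives $\omega^{n-2}=1$. At $v_1$
the multiset is therefore stable under inversion and has product $1$, so it
splits into $n/2$ pairs, each with product $1$.

For $n=7$ the element acts by $m\mapsto-m$. All $m$ with $|m|$ even occur, so
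$\{a_i\}$ is stable under $y\mapsto\eta/y$ for a sign $\eta$. Hence it contains
three disjoint pairs, each with product $\eta$.

In each case, two different unions of $k/2$ pairs give $k$-element sets $I,I'$
with $\#(I\smallsetminus I')=2$ and $\prod_Ia_i=\prod_{I'}a_i=1$ at $v_1$. The
roots $(1;\epsilon_I)$ and $(1;\epsilon_{I'})$ of $M_\beta$ are orthogonal. On
the line $w+ku=1$, the inducing character of $T(F_{v_1})$ restricts to
$|\cdot|$ on both of these coroots. So the irreducible spherical representation
$\Theta$ of $M_\beta(F_{v_1})$ with this parameter is a subquotient of a
representation induced from a character of a parabolic of semisimple rank two.

Square-integrable forms generate semisimple representations. At a generic point
of the line, the residue of the rank one operator therefore maps a section
spherical at $v_1$ into a sum of copies of the representation induced from
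$\Theta$. By Lemma~\ref{le:av}, $\Av$ annihilates the image. Since $\Av$
commutes with all the intertwining operators and the pole is simple, the claim
follows.
\end{proof}

\medskip

We can now prove Theorem~\ref{th:main}. Take $\Pi=\pi$, and suppose that
$L(1/2,\pi\times\sigma)=0$ for all $\sigma\in\FF$. Local $L$-factors have no
zeros, so $L^S(s,\pi\times\sigma)$ vanishes at $1/2$ to at least the same order
as $L(s,\pi\times\sigma)$. Let $f$ be the adapted section which is the
normalized spherical section outside $S$. By Proposition~\ref{pr:res},
\begin{equation}\label{eq:nonzero}
\lim_{u\to0^+}\RR_f(u)\ne0 .
\end{equation}

Suppose first that $n$ is odd or $\omega\ne1$. By Propositions~\ref{pr:van}
and~\ref{pr:poles}, the function $(w-1)Z_f$ is holomorphic at $(0,1)$ and
divisible by $u$. So $\RR_f(0)=0$, contrary to \eqref{eq:nonzero}.

Suppose next that $n$ is even, $\omega=1$ and $\pi$ is self-dual. At every
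place, at least one of $\pi_v$ and $\sigma_v$ has a Langlands parameter of the
form $\rho\oplus\rho^\vee$: this holds for $\sigma_v$ if
$v\in S\smallsetminus\{v_0\}$, and for the unramified $\pi_v$ otherwise. The
other parameter $\rho'$ is self-dual, of even dimension and of determinant one.
So the local root number is $\det(\rho\otimes\rho')(-1)=1$. Hence
$L(s,\pi\times\sigma)$ vanishes to even order at $1/2$, and
Proposition~\ref{pr:van} applies with $d=2$. Near $(0,1)$ we get
\[
Z_f=\frac{u^2Z^*(u,w)}{(w-1)(w+nu-1)}
\]
with $Z^*$ holomorphic. Then $\RR_f(u)=uZ^*(u,1)/n$, again contrary to
\eqref{eq:nonzero}.

Suppose finally that $n$ is even, $\omega=1$ and $\pi$ is not self-dual. By
strong multiplicity one, there is a place $v_2\notin S$ at which the multisets
$\{a_i\}$ and $\{a_i^{-1}\}$ differ. Let $\varphi$ be a section
\eqref{eq:special} at $v_2$, with $\phi$ the spherical vector. For $j\ge0$, let
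$f_j$ be the adapted section obtained from $f$ by putting
$f_{h(\varpi^j)\varphi}$ at $v_2$. Near $(0,1)$,
\[
Z_{f_j}=\frac{uZ_j^*(u,w)}{(w-1)(w+nu-1)}
\]
with $Z_j^*$ holomorphic. The residues in $w$ along the two lines are
$\RR_{f_j}(u)=Z_j^*(u,1)/n$ and $\RR_j'(u)=-Z_j^*(u,1-nu)/n$. Thus
$\RR'_j(0)=-\RR_{f_j}(0)$. Proposition~\ref{pr:res}, equation \eqref{eq:torus}
and the Casselman--Shalika formula give
\begin{equation}\label{eq:gen}
\sum_{j\ge0}\RR_{f_j}(0)X^j=C''\prod_{i=1}^n(1-a_iq^{-1}X)^{-1},\qquad C''\ne0 .
\end{equation}

On the other hand, the Weyl group of $M$ contains the element which changes the
signs of $\epsilon_1,\dots,\epsilon_n$. It sends $\beta_1$ to
$(1;\epsilon_{\{1,\dots,n\}})$. Since $\omega=1$, it carries the inducing data
$(\pi,u,w)$ to $(\tilde\pi,-u,w+nu)$. Let $\MM(u)$ be the associated
intertwining operator. By the functional equation of the Eisenstein series,
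$\RR_j'(u)$ is the residue $\RR_{\MM(u)f_j}(-u)$ formed with $\tilde\pi$.

For generic $u$ with $-\Rea u$ large, this residue is given by \eqref{eq:res}.
The operator $\MM(u)$ is factorizable and is defined by an integral inside $M$.
So by \eqref{eq:lift}, the only factor depending on $j$ is
$\ell_{v_2}(h(\varpi^j)\MM_{v_2}(u)\varphi)$, formed with $\tilde\pi$ and $-u$.
The section $\MM_{v_2}(u)\varphi$ is rational in $q^{-u}$. Clearing
denominators and applying Lemma~\ref{le:rec}, we find that $\RR_j'(u)$
satisfies the recurrence with characteristic polynomial
$\prod_i(X-a_i^{-1}q^{u-1})$, for $j$ beyond a bound independent of $u$. By
analytic continuation this remains true at $u=0$. Now \eqref{eq:gen} shows that
\[
\prod_{i=1}^n\frac{1-a_i^{-1}q^{-1}X}{1-a_iq^{-1}X}
\]
is a polynomial, which contradicts the choice of $v_2$.

All three cases are impossible, so some $\sigma\in\FF$ satisfies \eqref{eq:nv}.
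Varying $\sigma_0$ gives infinitely many such $\sigma$, and
Theorem~\ref{th:main} is proved.

\medskip

For Theorem~\ref{th:sim}, we remove repetitions among the $\pi_i$ and add Hecke
characters, so that the $\pi_i$ are distinct and $\sum n_i=7$. Let $\Pi$ be the
isobaric sum of the $\pi_i\otimes\chi$, and fix any $v_0$ and $\sigma_0$. Then
$E(f)$ is a cuspidal Eisenstein series for the Levi subgroup
$J_0=\iota^{-1}(\prod\GL_{n_i})$, restricted to a plane of parameters.

Let $\beta=(c;m)$ be a root in \eqref{eq:roots} with $c>0$ and $m\ne0$, and let
$m^{(i)}$ be the sum of the coordinates of $m$ in the $i$th block. Average
$420\beta$ over the Weyl group of $J_0$. Since each $n_i$ divides $420$, the
result is a central cocharacter of $J_0$. A non-trivial relative Weyl element
of $M_\beta$ inverts it. So the operator for $\beta$ can be singular at $(0,1)$
only if
\[
\chi^{840|m|}\prod_i\omega_i^{840m^{(i)}/n_i}=1,
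\]
where $\omega_i$ is the central character of $\pi_i$. There are finitely many
such relations, and in each of them $|m|>0$. All of them fail if $\chi$ has
sufficiently large prime order.

For such $\chi$ only $\beta_1$ gives a singularity, and $(w-1)Z_f$ is
holomorphic at $(0,1)$. As in the first case above, Propositions~\ref{pr:van}
and~\ref{pr:res} show that $L(1/2,\Pi\times\sigma)\ne0$ for some
$\sigma\in\FF$. Varying $\sigma_0$ proves Theorem~\ref{th:sim}.

\end{document}
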